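\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}

\title[Maximal operators of Gibbs diffusions]{Dimension-free weak type $(1,1)$ for the maximal operators of Gibbs diffusions and of compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the reversible diffusion given by a potential $U$ on Euclidean space or on a flat torus. Its maximal operator, taken over a bounded time interval, is shown to be of weak type $(1,1)$ for the measure $e^{-U}dx$. The constant depends only on the interval and on two Hessian bounds, and not on the dimension. No explicit kernel, product structure or convexity of $U$ is needed. We deduce a weak type $(1,1)$ bound, uniform in the volume and valid at every temperature, for the Langevin dynamics of lattice spin and gauge systems with compact structure group. We also show that one absolute constant serves for the heat maximal operators of all compact Lie groups and all compact symmetric spaces.
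\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $\mathbb X$ be $\R^n$ or a flat torus of dimension $n$, and let $U$ be a smooth function on $\mathbb X$ such that $d\mu=e^{-U}dx$ is a probability measure. The Kolmogorov operator
\begin{equation}\label{gen}
\cL=\tfrac12\,(\Delta-\nabla U\cdot\nabla)
\end{equation}
generates a semigroup $(P_t)_{t>0}$ which is symmetric in $L^2(\mu)$. For $0<T\le\infty$ we consider the maximal operator
\[
P_*^Tf(x)=\sup_{0<t<T}|P_tf(x)|.
\]
It is bounded on $L^p(\mu)$ for $p>1$, with a bound depending only on $p$ \cite{Stein}. We are interested in the endpoint inequality
\begin{equation}\label{weak}
\mu\{P_*^Tf>\alpha\}\le \frac{\mathsf C}{\alpha}\,\|f\|_{L^1(\mu)},\qquad \alpha>0,
\end{equation}
with a constant $\mathsf C$ independent of the dimension. One cannot expect this from symmetry and positivity alone. Indeed, Ornstein \cite{Or} showed that the powers of a self-adjoint Markov operator need not converge almost everywhere on $L^1$.

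When $U$ is quadratic, $(P_t)$ is a symmetric Ornstein--Uhlenbeck semigroup. In the standard case, \eqref{weak} is due to Muckenhoupt \cite{Mu} for $n=1$ and to Sj\"ogren \cite{Sj} for all $n$. Casarino, Ciatti and Sj\"ogren proved it for normal Ornstein--Uhlenbeck semigroups \cite{CCS1} and then for general ones \cite{CCS2}. These proofs rest on the Mehler kernel, and their constants depend on $n$. Bogachev \cite{Bo} asked whether this dependence is necessary.

For the heat semigroup of $\R^n$, Spector and Stockdale \cite{SS} recently obtained the constant $O(\log n)$. Wang, Yu, Zhang, Zhang and Zhao \cite{W} improved it to $O(\log\log n)$. They also showed that the dimension-free problems for the heat semigroup, for the standard Ornstein--Uhlenbeck semigroup and for averages over Euclidean balls are equivalent. All these results concern Gaussian kernels.

Our aim is a dimension-free estimate that allows interactions and curvature. Set
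\[
W=\tfrac18|\nabla U|^2-\tfrac14\Delta U,
\]
and assume that for some $K>0$, in the sense of quadratic forms,
\begin{equation}\label{hyp}
-K\le\nabla^2U\le K,\qquad \nabla^2W\le K^2 .
\end{equation}

\begin{theorem}\label{main}
Assume \eqref{hyp}. Then \eqref{weak} holds with $\mathsf C=C(1+KT)$, where $C$ is an absolute constant. If $-\cL$ has a spectral gap $\lambda>0$, it holds for $T=\infty$ with $\mathsf C=C(1+K/\lambda)$.
\end{theorem}

Next, let $G$ be a compact connected Lie group with a bi-invariant metric. Formula \eqref{gen} makes sense on $G$, and $\mu$ is now the normalization of $e^{-U}$ times Haar measure.

\begin{theorem}\label{lattice}
Fix a compact connected Lie group $G_0$ with a bi-invariant metric, and a number $a\ge1$. Let $G=G_0^{\mathcal S}$ for a finite set $\mathcal S$, and let $U=\sum_\gamma U_\gamma$. Assume that each $U_\gamma$ is smooth, depends on at most $a$ coordinates and has $C^4$ norm at most $a$, and that each coordinate occurs in at most $a$ terms. Then \eqref{weak} holds with $\mathsf C=C(G_0,a)(1+T)$, independently of $\mathcal S$.
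\end{theorem}

This covers the Langevin dynamics of the $XY$ model and of lattice Yang--Mills theory, at any coupling. After lifting from spheres to $SO(N)$, it also covers the $O(N)$ models. When there is no potential, the constant does not depend on the group either.

\begin{theorem}\label{groups}
There is an absolute constant $\mathsf C$ such that \eqref{weak} holds with $T=\infty$ for the heat semigroup of every compact connected Lie group $G$ with a bi-invariant metric. The same is true for every normal homogeneous space $G/H$, in particular for every compact Riemannian symmetric space.
\end{theorem}

The Gaussian cases are included. For $U=\sum\lambda_jx_j^2+\mathrm{const}$, Theorem \ref{main} gives \cite[Theorem 2.1]{CCS1} with the constant $C\lambda_{\max}/\lambda_{\min}$. Large tori give the heat semigroup of $\R^n$, and hence Euclidean balls by \cite[Theorem B]{W}. We do not treat nonsymmetric drifts. The method also needs continuous shifts, and it does not decide the corresponding question for jump semigroups such as that of the discrete cube.

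The idea of the proof is as follows. The function $v=\log(1+P_tf)$ has finite Dirichlet energy in space-time, and it is semiconvex in $x$. So if it is large at $x$, it is large at one of the points $x\pm h$ when $h$ is small. We run a diffusion that ends at a point where $\sup_tv$ is large, and build a symmetric random shift $h$ from its drift. The shift first raises and then restores the density of the path measure. Doing this at different places produces nearly singular measures, and a function of small energy cannot be large for all of them.

The use of semiconvexity together with a perturbation of the F\"ollmer drift comes from the work of Eldan and Lee \cite{EL} and Lehec \cite{Le} on Talagrand's conjecture, which concerns a single time $t$. The semiconvexity is a version of Hamilton's estimate \cite{Ha}. The path space is that of Rota's dilation \cite{Ro}, and our measure on it is a spine measure in the sense of \cite{LPP}. The passage from flat space to a group is a finite-dimensional relative of the use of the It\^o map in \cite{Gr}.

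In Section \ref{scale} we reduce Theorem \ref{main} to Proposition \ref{key}, which involves one time scale. Sections \ref{paths} and \ref{shifts} introduce the path measure and estimate $v$ along shifted paths. The shift is constructed in Section \ref{construction}, and its main property is proved in Section \ref{decay}. Theorems \ref{lattice} and \ref{groups} are deduced in Section \ref{compact}. Section \ref{large} shows that the improvement for large $t$ found in \cite{CCS2} has no dimension-free version.

Unless otherwise stated, $c$ and $C$ are positive absolute constants, and $x\lesssim y$ means $x\le Cy$. Functions on a torus are regarded as periodic functions on $\R^n$.

\section{Restriction to one time scale}\label{scale}

Since $\nabla U$ is Lipschitz, the equation
\begin{equation}\label{sde}
dY=dB-\tfrac12\nabla U(Y)\,ds
\end{equation}
has global strong solutions, and $P_t$ has a smooth, positive kernel. We shall use the Bakry--\'Emery gradient bound and the integrated Bochner inequality (see \cite{BGL}):
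\begin{equation}\label{BE}
|\nabla P_tg|\le e^{Kt/2}P_t|\nabla g|,\qquad
\int|\nabla^2g|_{HS}^2\,d\mu\le\int\big(4|\cL g|^2+K|\nabla g|^2\big)d\mu .
\end{equation}

For $f\ge0$, the function $t\mapsto P_tf(x)$ is lower semicontinuous. It is therefore enough to prove \eqref{weak} with the supremum taken over a finite set of times. By density we may then assume that $0\le f\in C_c^\infty$. Put
\[
u(t,x)=P_tf(x),\qquad v=\log(1+u).
\]
The functions $v$, $\nabla v$, $\partial_tv$ and $\cL v$ are bounded on bounded time intervals, and
\begin{equation}\label{super}
\partial_tv-\cL v=\tfrac12|\nabla v|^2\ge0,\qquad P_rv(t,\cdot)\le v(t+r,\cdot).
\end{equation}
Integrating the equation and using $0\le v\le u$, we get
\begin{equation}\label{energy}
\int_0^\infty\!\!\int|\nabla v|^2\,d\mu\,dt\le2\|f\|_1 .
\end{equation}

\begin{lemma}\label{convex}
If $0<T\le1/K$ and $t\ge T$, then
\[
v(t,x+h)+v(t,x-h)\ge2v(t,x)-2|h|^2/T .
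\]
\end{lemma}

\begin{proof}
We have $e^{-U/2}\cL e^{U/2}=\frac12\Delta-W$. By the Feynman--Kac formula, the transition density of \eqref{sde} in $\R^n$ at time $T$ is the expectation of
\[
(2\pi T)^{-n/2}\exp\Big(\frac{U(x)-U(y)}2-\frac{|x-y|^2}{2T}-\int_0^TW\Big(x+\frac sT(y-x)+\eta_s\Big)ds\Big),
\]
where $\eta$ is a Brownian bridge. The Hessian in $x$ of the exponent is at least $-K/2-1/T-K^2T/3\ge-2/T$. Since $P_tf=P_T(P_{t-T}f)$, the Cauchy--Schwarz inequality gives
\[
u(t,x+h)\,u(t,x-h)\ge e^{-2|h|^2/T}u(t,x)^2 .
\]
The same inequality follows for $1+u$.
\end{proof}

\begin{proposition}\label{key}
Let $0<T\le1/K$ and $t_0\ge T$. Let $E\subset\mathbb X$ be measurable, and let $x\mapsto t(x)\in[t_0,t_0+T]$ be a measurable function on $E$ with finitely many values. If
\[
v(t(x),x)\ge13\quad\text{and}\quad v(t(x)+2T,x)\le2,\qquad x\in E,
\]
then
\[
\mu(E)\lesssim\int_{t_0}^{t_0+2T}\!\!\int|\nabla v|^2\,d\mu\,dt .
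\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{key}]
By homogeneity we take $\alpha=e^{13}$. Let $E$ be the level set, and choose $t(x)$ with $u(t(x),x)>e^{13}$ for $x\in E$.

Suppose first that all the times are at most $1/K$. By the maximal ergodic theorem \cite[VIII.7]{DS}, we may remove from $E$ a set of measure at most $C\|f\|_1$ and assume that $\int_0^tu(\tau,x)\,d\tau\le t$ for all $t>0$ and $x\in E$. For $T\le1/K$ let
\[
E_T=\{x\in E:\ T\le t(x)\le2T,\ \ u(t(x)+2T,x)\le6\}.
\]
The mean of $u(\cdot,x)$ over $[2t(x),3t(x)]$ is at most $3$. So each $x\in E$ belongs to $E_T$ for at least half of the values $T\in[t(x)/2,t(x)]$. Proposition \ref{key} and \eqref{energy} give
\[
\mu(E)\lesssim\int_0^{1/K}\mu(E_T)\frac{dT}T\lesssim\int_0^\infty\frac{dT}T\int_T^{3T}\!\!\int|\nabla v|^2d\mu\,dt\lesssim\|f\|_1 .
\]
Applying this result to the functions $P_{i/K}f$, $i=0,1,\dots$, we obtain the first assertion.

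For the second, we may assume that $\|f\|_1\le1$ and that all the times exceed $1/K$. Since $\int v\,d\mu\le1<\log7$, the Chebyshev and Poincar\'e inequalities and \eqref{energy} yield
\[
\int_0^\infty\mu\{u(t,\cdot)>6\}\,dt\lesssim\|f\|_1/\lambda .
\]
After removing a set of measure at most $CK\|f\|_1/\lambda$, we can assume that $\{t:u(t,x)>6\}$ has length at most $1/(2K)$ for $x\in E$. Then there is a $T\in[1/(2K),1/K]$ such that $u(t(x)+2T,x)\le6$ on at least half of $E$. Now apply Proposition \ref{key} with $t_0=iT$ and sum over $i\ge1$.
\end{proof}

The next four sections contain the proof of Proposition \ref{key}. After a parabolic dilation and a translation in time, we have $T=1$, $K\le1$ and $t_0=0$. Lemma \ref{convex} then implies
\begin{equation}\label{pm}
\max_\pm v(t,x\pm h)\ge v(t,x)-1,\qquad t\ge0,\quad|h|\le1 .
\end{equation}
We write $p=\mu(E)>0$ and $\cE=\int_0^2\!\int|\nabla v|^2d\mu\,dt$, and must show that $p\lesssim\cE$.

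\section{Paths and labels}\label{paths}

A \emph{label} of generation $j\ge0$ is a pair $I=(j,i)$ with $i\in\Z$. Its center is $t_I=i2^{-j}$, and its hat function is $\varphi_I(t)=(1-|2^jt-i|)_+$. If $I'$ runs over generation $j+l$, then
\begin{equation}\label{hats}
\varphi_I=\sum_{I'}\varphi_I(t_{I'})\,\varphi_{I'},\qquad\sum_{I'}\varphi_I(t_{I'})=2^l .
\end{equation}
For $0\le s<1$, define $j(s)$ by $2^{-j(s)-1}<1-s\le2^{-j(s)}$. For integers $l\ge-j(s)$ put
\[
s_l=1-2^{-l}(1-s),
\]
so that $j(s_l)=j(s)+l$.

Under the reference measure $\bP$, the path $(Y_s)_{0\le s\le1}$ solves \eqref{sde} with initial law $\mu$. The labels $I_0,I_1,\dots$ form an independent Markov chain. Here $I_0$ is $(0,0)$ or $(0,1)$ with equal probabilities, and the chain moves from $I$ to a label $I'$ of the next generation with probability $\varphi_I(t_{I'})/2$. The hat functions of one generation sum to $1$, so by induction
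\begin{equation}\label{marg}
\bP(I_j=I)\le2^{-j-1}.
\end{equation}
Let $\cF_s$ be generated by the path up to time $s$ and the labels $I_0,\dots,I_{j(s)}$. We call $I_{j(s)}$ the current label.

Let $E_t=\{x\in E:t(x)=t\}$. Under a second measure $\bQ$, the path is conditioned on $Y_1\in E$, and we set $\mathbf t=t(Y_1)$. Given the path, $I_0$ equals $I$ with probability $\varphi_I(\mathbf t)$, and the labels move from $I$ to $I'$ with probability $\varphi_I(t_{I'})\varphi_{I'}(\mathbf t)/\varphi_I(\mathbf t)$. The symbol $\E$ without subscript refers to $\bQ$.

Define
\[
m_t(s,y)=P_{1-s}\mathbf 1_{E_t}(y),\qquad m_I(s,y)=\sum_t\varphi_I(t)\,m_t(s,y).
\]
Each $m_I$ is either identically zero or smooth and positive, and only labels of the second kind occur under $\bQ$. With $I$ the current label, let
\[
m_s=m_I(s,Y_s),\qquad w_s=\nabla\log m_I(s,Y_s),
\]
and put $w_s=0$ if $m_I=0$. Since the $E_t$ are disjoint, we have the basic bound
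\begin{equation}\label{barrier}
m_s\le1 .
\end{equation}
It follows from the definitions that
\begin{equation}\label{density}
D_s:=\frac{d\bQ}{d\bP}\Big|_{\cF_s}=\frac{2^{j(s)+1}m_s}p,\qquad
\bQ(\mathbf t=t\mid\cF_s)=\frac{\varphi_I(t)\,m_t(s,Y_s)}{m_s}.
\end{equation}
Thus $\beta_s=B_s-\int_0^sw$ is a Brownian motion under $\bQ$. The pair $(I_{j(s)},Y_s)$ is a time-inhomogeneous strong Markov process, and for $F\ge0$ and $l\ge0$
\begin{equation}\label{trans}
\E\big[F(I_{j(s)+l},Y_{s_l})\mid\cF_s\big]=\frac1{m_s}\sum_{I'}\varphi_I(t_{I'})\,P_{s_l-s}\big(m_{I'}(s_l,\cdot)F(I',\cdot)\big)(Y_s).
\end{equation}

The size of the drift will be measured by
\[
b_s=\sum_{l\ge0}2^{-l}\,\E\big[1+|w_{s_l}|\mid\cF_s\big].
\]

\begin{lemma}\label{moments}
Let $S\le S'<1$ be stopping times, and let $\E_S$ denote conditional expectation given $\cF_S$. Then
\begin{align}
\E_S\int_S^1|w|\,ds&\lesssim1+\log(1/m_S),\label{mom1}\\
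\E_S\int_S^{S'}m\,b^2\,ds&\lesssim1+\E_S\int_S^{S'}m^{1/2}|w|^2\,ds.\label{mom2}
\end{align}
\end{lemma}

\begin{proof}
In this proof, $S_l$ stands for $1-2^{-l}(1-S)$, and similarly for $S'_l$. Between label changes, $dm=m|w|^2ds+m\,w\cdot d\beta$. So $\log D$ has drift $|w|^2/2$, and its jumps have nonnegative conditional means by Jensen's inequality. With \eqref{barrier} this gives
\[
\tfrac12\,\E_S\int_S^{S_l}|w|^2ds\le l\log2+\log(1/m_S).
\]
Now \eqref{mom1} follows from the Cauchy--Schwarz inequality on each interval $[S_{l-1},S_l]$.

The process $m^{1/2}$ takes values in $[0,1]$ and has drift $\frac38m^{1/2}|w|^2$. It jumps at most $l$ times in $(S',S'_l]$. Hence
\begin{equation}\label{over}
\E_S\int_{S'}^{S'_l}m^{1/2}|w|^2ds\lesssim l+1 .
\end{equation}
By \eqref{trans} and \eqref{hats}, $\E[1/m_{s_l}\mid\cF_s]\le2^l/m_s$. Therefore
\[
m_s\,\E\big[|w_{s_l}|\mid\cF_s\big]^2\le m_s\,\E\big[m_{s_l}^{-1/2}\mid\cF_s\big]\,\E\big[m_{s_l}^{1/2}|w_{s_l}|^2\mid\cF_s\big]\le2^{l/2}\,\E\big[m_{s_l}^{1/2}|w_{s_l}|^2\mid\cF_s\big].
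\]
Since $ds=2^lds_l$, Minkowski's inequality bounds the square root of the left side of \eqref{mom2} by
\[
2+\sum_{l\ge0}2^{-l/4}\Big(\E_S\int_S^{S'_l}m^{1/2}|w|^2ds\Big)^{1/2}.
\]
It remains to apply \eqref{over}.
\end{proof}

\section{Shifted paths}\label{shifts}

\subsection{A square function}
Fix $0\le\psi\in C_c^\infty(0,1/2)$ with integral $1$. Let $v^\circ$ equal $v$ for $0\le t\le2$ and $0$ for other $t$. For $0<r\le1$ set
\[
V_r(t,\cdot)=\int\psi(\theta)\,P_{(1-\theta)r}\,v^\circ(t+\theta r,\cdot)\,d\theta .
\]
This function is nonnegative and smooth in $(t,x)$. For $0\le t\le1$, \eqref{super} implies
\begin{equation}\label{V}
\partial_rV_r\ge\cL V_r,\qquad P_1V_1(t,\cdot)\le v(t+2,\cdot),
\end{equation}
and $V_r(t,\cdot)\to v(t,\cdot)$ uniformly as $r\to0$.

With $r=1-s$ and $j=j(s)$, we define the following functional of the path and the labels:
\[
A_s=\big|\nabla V_r(t_{I_j},Y_s)-\nabla V_{2r}(t_{I_{j-1}},Y_{s_{-1}})\big|+\sum_{i=1}^2r^i\sup_{|t-t_{I_j}|\le2^{-j}}\big|\partial_t^i\nabla V_r(t,Y_s)\big| .
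\]
For $j=0$ the term containing $V_{2r}$ is omitted. By telescoping,
\begin{equation}\label{tele}
|\nabla V_r(t,Y_s)|\lesssim\sum_{l=0}^{j}A_{s_{-l}}\qquad\text{if }|t-t_{I_j}|\le2^{-j}.
\end{equation}

\begin{lemma}\label{square}
One has $\ \E_\bP\int_0^12^{j(s)+1}A_s^2\,ds\lesssim\cE$.
\end{lemma}

\begin{proof}
Let $\|\cdot\|$ be the norm of $L^2(\R\times\mathbb X,dt\,d\mu)$. In the joint functional calculus of $-i\partial_t$ and $-\cL$, with variables $\tau\in\R$ and $\lambda\ge0$, the map $v^\circ\mapsto V_r$ has the multiplier $\sigma(r\tau,r\lambda)$, where
\[
\sigma(\tau,\lambda)=\int\psi(\theta)\,e^{i\theta\tau-(1-\theta)\lambda}d\theta .
\]
This function decays rapidly in $|\tau|+\lambda$, and $|\sigma-1|\lesssim|\tau|+\lambda$. Since $\|\nabla g\|^2=2\langle g,-\cL g\rangle$, the spectral theorem shows that $\|\nabla V_r\|^2\le\cE$, and that each of the quantities
\begin{equation}\label{list}
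\|(r\partial_t)^i\nabla(V_r-V_{2r})\|^2,\qquad r\|(r\partial_t)^i\cL V_r\|^2,\qquad\|(r\partial_t)^{i+1}\nabla V_r\|^2\qquad(0\le i\le2)
\end{equation}
has integral at most $C\cE$ with respect to $dr/r$.

For $j\ge1$, the first term of $A_s$ is at most
\begin{multline*}
\big|\nabla V_r(t_{I_j},Y_s)-\nabla V_r(t_{I_j},Y_{s_{-1}})\big|+\big|\nabla(V_r-V_{2r})(t_{I_j},Y_{s_{-1}})\big|\\
+2r\sup_{|t-t_{I_j}|\le2^{-j}}\big|\partial_t\nabla V_{2r}(t,Y_{s_{-1}})\big| .
\end{multline*}
By stationarity, $\E_\bP|g(Y_s)-g(Y_{s-r})|^2\le r\int|\nabla g|^2d\mu$. So for a fixed label, \eqref{BE} bounds the mean square of the first term here by $r\int(4|\cL V_r|^2+|\nabla V_r|^2)(t_{I_j},\cdot)\,d\mu$.

Now use \eqref{marg} and the one-dimensional inequality
\[
\sum_{I\text{ of generation }j}\ \sup_{|t-t_I|\le2^{-j}}|g(t)|^2\lesssim\frac1r\int_\R\big(|g|^2+|rg'|^2\big)dt .
\]
They show that $\E_\bP2^{j+1}A_s^2$ is at most $C\cE$ plus $C/r$ times the sum of the quantities \eqref{list}, the last of which is also taken at $2r$. The same holds for $j=0$. Integration in $r$ ends the proof.
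\end{proof}

\subsection{Admissible shifts}
Fix a terminal time $s^*<1$. No constant will depend on it. We add to the probability space some auxiliary random variables, independent of the path and the labels under both $\bP$ and $\bQ$. Let $\cG_s$ be generated by $\cF_s$ and these variables.

A shift $h_s=\int_0^s\xi$ is \emph{admissible} if $\xi$ is $\cG$-adapted, vanishes after $s^*$, and satisfies $|\xi|\le|w|$ and $\int|\xi|^2ds\le1$. Then $|h|\le1$. Put
\begin{equation}\label{J}
\begin{gathered}
Y'=Y+h,\qquad\zeta=\xi+\tfrac12\big(\nabla U(Y')-\nabla U(Y)\big),\\
J_s=\exp\Big(\int_0^s\zeta\cdot dB+\frac12\int_0^s|\zeta|^2\Big).
\end{gathered}
\end{equation}
Notice that $|\zeta-\xi|\le|h|$. Let $A'_s$ be the functional $A_s$ evaluated at $Y'$ and the same labels.

\begin{lemma}\label{pairing}
For every admissible shift and every stopping time $\vartheta\le s^*$,
\[
\E\,V_{1-\vartheta}(\mathbf t,Y'_\vartheta)\le2+C\,\E\int_0^\vartheta A'_s\,b_s\,ds .
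\]
\end{lemma}

\begin{proof}
By symmetry, \eqref{V} and the hypothesis of Proposition \ref{key},
\[
\E\,V_1(\mathbf t,Y_0)=\frac1p\sum_t\int_{E_t}P_1V_1(t,\cdot)\,d\mu\le2 .
\]
Given $\mathbf t=t$, the labels are independent of the path, and $B$ has the drift $\nabla\log m_t(s,Y_s)$. Write $a(t)=\nabla V_{1-s}(t,Y'_s)$. We apply It\^o's formula and \eqref{V}, and then condition on $\cG_s$ by means of \eqref{density}. This gives
\[
\E\,V_{1-\vartheta}(\mathbf t,Y'_\vartheta)\le2+\E\int_0^\vartheta\Big(a(\mathbf t)\cdot\zeta+a(t_I)\cdot w+\frac1{m_s}\sum_tg(t)\cdot\nabla m_t(s,Y_s)\Big)ds,
\]
where $I$ is the current label and $g(t)=\varphi_I(t)(a(t)-a(t_I))$.

By \eqref{tele}, the first two terms of the integrand are at most $C(1+|w_s|)\sum_lA'_{s_{-l}}$. In the $l$th term of this sum we take $s_{-l}$ as the new variable. The total contribution is then at most
\[
C\sum_{l\ge0}2^{-l}\,\E\int_0^\vartheta A'_s\,(1+|w_{s_l}|)\,ds=C\,\E\int_0^\vartheta A'_sb_s\,ds .
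\]

The function $g$ vanishes at all centers of generation $j=j(s)$, and between them $|g''|\lesssim4^jA'_s$. So in its Faber--Schauder expansion $g=\sum c_{I'}\varphi_{I'}$, only generations $j+l$ with $l\ge1$ occur, and $|c_{I'}|\lesssim4^{-l}A'_s$. Moreover, $c_{I'}=0$ unless $\varphi_I(t_{I'})\ge2^{-l}$. The third term is thus at most
\[
\frac{CA'_s}{m_s}\sum_{l\ge1}2^{-l}\sum_{I'}\varphi_I(t_{I'})\,|\nabla m_{I'}(s,Y_s)| .
\]
By \eqref{BE}, $|\nabla m_{I'}(s,\cdot)|\lesssim P_{s_l-s}|\nabla m_{I'}(s_l,\cdot)|$. So \eqref{trans} bounds the last expression by $CA'_sb_s$.
\end{proof}

\subsection{A likelihood ratio}
Let $\bP'=J_{s^*}^{-1}\bP$. By Girsanov's theorem, $B+\int\zeta$ is a $\cG$-Brownian motion under $\bP'$ up to time $s^*$. The path $Y'$ solves \eqref{sde} with this driving process, and the labels keep their transition probabilities. So under $\bP'$, the labels and $Y'$ evolve as the labels and $Y$ do under $\bP$. For stopping times $S\le S'\le s^*$ and $\cG_{S'}$-measurable $F\ge0$, Bayes' rule gives
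\begin{equation}\label{bayes}
\E\Big[\frac F{D_{S'}J_{S'}}\Bigm|\cG_S\Big]\le\frac{\E_{\bP'}[F\mid\cG_S]}{D_SJ_S}.
\end{equation}
Define
\[
Z=\int_0^{s^*}2^{j(s)+1}(A'_s)^2ds,\qquad R_s=\frac{\E_{\bP'}[Z\mid\cG_s]}{D_sJ_s}.
\]
The numerator of $R_s$ is a fixed functional of $Y'$ and the labels up to time $s$. So $R_s$ does not depend on how the shift continues after $s$. By \eqref{bayes}, $R$ is a $\bQ$-supermartingale. Lemma \ref{square}, \eqref{density} and \eqref{bayes} give
\begin{equation}\label{R}
\E R_0\lesssim\cE,\qquad\E\Big[\int_S^{s^*}\frac{(A'_s)^2}{m_sJ_s}\,ds\Bigm|\cG_S\Big]\le\frac{R_S}p .
\end{equation}
We shall choose the shift so that $R$ decays.

\section{The construction of the shift}\label{construction}

Fix a smooth function $g:\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Fix also a smooth $\chi:\R\to[-1,1]$ supported in $[0,1]$, with $\chi=1$ on $[\frac15,\frac25]$ and $\chi=-1$ on $[\frac35,\frac45]$. For integers $k\ge1$ let
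\[
\omega(k)=\exp(k^{9/10}),\qquad d_k=\lfloor k^{4/5}\rfloor,\qquad\chi_k(q)=d_k\,\chi(q/k^{10}).
\]
Let $\kappa_0$ be a large integer, to be taken as an absolute constant.

We divide $[0,s^*]$ into \emph{stages} $[S^\nu,S^{\nu+1}]$, starting with $S^0=0$. In stage $\nu$ we put $\kappa=\kappa_0+\nu$. We introduce the depth $x_s=\kappa-\log m_s$ and the clocks
\begin{equation}\label{clocks}
\Gamma_k(s)=\int_{S^\nu}^sg(x-k)\,|w|^2,\qquad\Gamma(s)=\sum_{k\ge\kappa}\frac{\Gamma_k(s)}{\omega(k)} .
\end{equation}
By \eqref{barrier}, $\Gamma_k=0$ for integers $k<\kappa$. The stage ends when $\Gamma$ reaches $\kappa$, or at $s^*$ if this comes first. Along each path $w$ is bounded on $[0,s^*]$, so there are finitely many stages. For all $k$ we have
\begin{equation}\label{threshold}
\Gamma_k(S^{\nu+1})\le\kappa\,\omega(k).
\end{equation}
It follows that
\begin{equation}\label{stageenergy}
\int_{S^\nu}^{S^{\nu+1}}m^{1/2}|w|^2ds\lesssim\sum_{k\ge\kappa}e^{(\kappa-k)/2}\,\Gamma_k(S^{\nu+1})\lesssim\kappa\,\omega(\kappa).
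\end{equation}

Each stage has its own independent auxiliary variables. They are a random sign $\varepsilon$ and, for each $k\ge\kappa$, an exponential variable $q_k$ with mean $\omega(k)$. Let $k$ be the index for which $\Gamma_k$ first passes $q_k$, and write $q=q_k$. For the rest of the stage we set
\begin{equation}\label{bump}
\xi_s=\varepsilon\,\chi_k'(\Gamma_k(s)-q)\,g(x_s-k)\,w_s ,
\end{equation}
and we call this the \emph{bump} $(k,q,\varepsilon)$. Before that time, or if no clock passes its level during the stage, $\xi=0$.

Given the path and the labels, there is no bump with probability $\exp(-\Gamma(S^{\nu+1}))$. The law of the bump is dominated by
\begin{equation}\label{law}
\frac{dq}{2\,\omega(k)},\qquad k\ge\kappa,\quad0<q<\Gamma_k(S^{\nu+1}),\quad\varepsilon=\pm1 .
\end{equation}
A bump satisfies
\begin{equation}\label{cost}
\int|\xi|^2ds\lesssim k^{-8},\qquad\Lambda_s:=\int_{S^\nu}^s\xi\cdot w=\varepsilon\,\chi_k(\Gamma_k(s)-q).
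\end{equation}
It therefore moves $h$ by at most $Ck^{-4}$, and the shift is admissible if $\kappa_0$ is large. Since the stages and the clocks depend only on $Y$ and the labels, reversing all the signs changes $h$ into $-h$.

Write $\log J_s=\int_0^s\xi\cdot w+N_s$, where
\begin{equation}\label{N}
N_s=\int_0^s\zeta\cdot d\beta+\frac12\int_0^s|\zeta|^2+\int_0^s(\zeta-\xi)\cdot w .
\end{equation}
Call a bump unfinished if $\Gamma_k(S^{\nu+1})\le q+k^{10}$. Let $\vartheta$ be the least of three times: $s^*$, the first time $|N|$ reaches $1$, and the end of the first stage with an unfinished bump.

\begin{lemma}\label{stop}
If $\kappa_0$ is large, then $\bQ(\vartheta<s^*)\le1/4$.
\end{lemma}

\begin{proof}
By \eqref{law}, stage $\nu$ has an unfinished bump with probability at most $\sum_{k\ge\kappa}k^{10}/\omega(k)$. The sum of these bounds over $\nu$ is small. By \eqref{cost}, $\int|\zeta|^2\lesssim\kappa_0^{-6}$, which controls the first two terms in \eqref{N}.

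When a bump of index $k$ starts, we have $x\le k+1$, and so $\log(1/m)\le k+1$. By \eqref{mom1}, the contribution of this bump to $\int|h||w|\,ds$ has conditional mean at most $Ck^{-3}$. Thus $\E\int|\zeta-\xi||w|\,ds\lesssim\kappa_0^{-2}$. The lemma follows from the inequalities of Doob and Markov.
\end{proof}

Let $\cH_\nu$ be generated by $\cF_{S^\nu}$ and the auxiliary variables of the earlier stages. The following lemma is proved in the next section.

\begin{lemma}\label{gain}
If $\kappa_0$ is large, then on the event $S^\nu<\vartheta$
\[
\E\big[R_{S^{\nu+1}}^{1/2}\,\mathbf 1_{\{S^{\nu+1}<\vartheta\}}\mid\cH_\nu\big]\le\tfrac12\,R_{S^\nu}^{1/2}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{key}]
In stage $\nu$ and before $\vartheta$, all earlier bumps are finished, so that $J_s\le e^{1+\Lambda_s}$. Fix $s$, the path and the labels. By \eqref{law}, the mean of $e^{\Lambda_s}$ over the auxiliary variables of the stage is at most
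\[
1+\sum_ke^{d_k}k^{10}/\omega(k)\lesssim1 .
\]
Hence \eqref{mom2} and \eqref{stageenergy} give, on the event $S^\nu<\vartheta$,
\[
\E\Big[\int_{S^\nu}^{S^{\nu+1}\wedge\vartheta}m\,J\,b^2\,ds\Bigm|\cH_\nu\Big]\lesssim\kappa\,\omega(\kappa).
\]
We combine this with \eqref{R} by the conditional Cauchy--Schwarz inequality, and then use Lemma \ref{gain}:
\begin{align*}
\E\int_0^\vartheta A'_sb_s\,ds&\lesssim p^{-1/2}\sum_{\nu\ge0}\big(\kappa\,\omega(\kappa)\big)^{1/2}\,\E\big[R_{S^\nu}^{1/2}\mathbf 1_{\{S^\nu<\vartheta\}}\big]\\
&\lesssim(\cE/p)^{1/2}\sum_{\nu\ge0}2^{-\nu}\big((\kappa_0+\nu)\,\omega(\kappa_0+\nu)\big)^{1/2}\lesssim(\cE/p)^{1/2}.
\end{align*}

On the other hand, $v(\mathbf t,Y_1)\ge13$, and $h_{s^*}$ is symmetric given the path. By \eqref{pm}, $v(\mathbf t,Y_1+h_{s^*})\ge12$ with probability at least $1/2$. Lemmas \ref{stop} and \ref{pairing} now imply
\[
3\le\E\big[v(\mathbf t,Y_1+h_{s^*})\mathbf 1_{\{\vartheta=s^*\}}\big]\le\E\,V_{1-\vartheta}(\mathbf t,Y'_\vartheta)+o(1)\le2+C(\cE/p)^{1/2}+o(1)
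\]
as $s^*\to1$. In the middle step we used that $V\ge0$, that $V_r\to v$ uniformly, and that $v$ is bounded and Lipschitz. Thus $p\lesssim\cE$.
\end{proof}

\section{The decay of the likelihood ratio}\label{decay}

We prove Lemma \ref{gain}. To each bump we attach an event which the shifted path is likely to belong to. The events for different values of $q$ will have small overlap.

Write $S=S^\nu$ and $S'=S^{\nu+1}$, and condition on $\cH_\nu$ throughout. Then $S$, $Y_S$, $h_S$ and the label at time $S$ are constants. By a \emph{trajectory} we mean the path and the labels on $[S,s^*]$. The clocks \eqref{clocks} are regarded as functionals of the trajectory on this whole interval.

Fix $k\ge\kappa$ and $\varepsilon$, and put
\[
\ell=\lceil8\log k\rceil,\qquad k^\pm=k+\ell\pm d_k,\qquad M=k^{14}\,\omega(k^+)/\omega(k).
\]
The strict concavity of $k\mapsto k^{9/10}$ gives
\[
\frac{\omega(k^+)\,\omega(k^-)}{\omega(k)^2}\le\exp\big(2\ell-c\,d_k^2\,k^{-11/10}\big)\le e^{-c\sqrt k}.
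\]
Also $\omega(k^+)/\omega(k)\le e^{\ell+d_k}$. So for large $\kappa_0$,
\begin{equation}\label{M}
M\le k^{-2}\omega(k),\qquad M\,k\,\omega(k^-)\le k^{-2}\omega(k).
\end{equation}

\subsection{The map given by one bump}
For $q>0$, define $\xi$ by \eqref{bump} on all of $[S,s^*]$, and let $\tilde h_s=\int_S^s\xi$. Let $\Psi_q$ be the map that replaces $Y$ by $\tilde Y=Y+\tilde h$ and keeps the labels. The symbols $\tilde m$, $\tilde w$, $\tilde x$, $\tilde D$ and $\tilde\Gamma_k$ denote our functionals evaluated at the image trajectory. We define $\tilde\zeta$, $\tilde J$ and $\tilde N$ as in \eqref{J} and \eqref{N}, with $\tilde h$ in place of $h$ and with integrals starting at $S$. Thus $\log\tilde J=\Lambda+\tilde N$. For stochastic integrals we use the pathwise versions of \cite{Ka}, which are nonanticipating and measurable in $q$ and the trajectory.

The map $\Psi_q$ is bijective, and its inverse is nonanticipating. Indeed, given $\tilde Y$ and the labels, the substitution $Y=\tilde Y-\tilde h$ turns \eqref{clocks} and \eqref{bump} into an ordinary differential equation for $(\tilde h,\Gamma_k)$. Its right-hand side is locally Lipschitz, and \eqref{cost} prevents explosion.

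Let
\[
L_s=m_s\tilde J_s/\tilde m_s,\qquad\gamma=\tilde w-w-\tilde\zeta .
\]
Under $\tilde\bP=\tilde J_{s^*}^{-1}\bP$, the image trajectory has the law $\bP$, so that $\tilde D$ is a martingale. By \eqref{bayes}, $1/L=\tilde D/(D\tilde J)$ is a $\bQ$-supermartingale, and it starts at $1$. Between label changes, It\^o's formula gives
\[
d\log(1/L)=\gamma\cdot d\beta-\tfrac12|\gamma|^2ds .
\]
Hence $L_s^{-1/2}\exp\big(\frac18\int_S^s|\gamma|^2\big)$ is also a supermartingale.

Let $\theta\le s^*$ be a stopping time and $F\in\cF_\theta$. Since $\Psi_q$ is injective,
\begin{equation}\label{image}
\bQ(\Psi_qF)=\frac{\E_{\tilde\bP}[\tilde D_{s^*}\mathbf 1_F]}{D_S}=\frac{\E_\bP[\tilde J_\theta^{-1}\tilde D_\theta\mathbf 1_F]}{D_S}=\E\big[L_\theta^{-1}\mathbf 1_F\big].
\end{equation}

\subsection{Events with small overlap}
Let $\tau_q=\inf\{s:\Gamma_k(s)>q\}\wedge s^*$, and call $[\tau_q,\tau_{q+k^{10}}]$ the \emph{window} of $q$. Let $\theta$ be the end of the window, or the first time at which $L\ge k^6$ if this comes earlier. Define $\cB_q=\cB^1_q\cup\cB^2_q$, where
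\[
\cB_q^1=\Psi_q\big\{L_\theta\ge k^6,\ \tilde\Gamma_k(\theta)<q+M\big\},\qquad
\cB_q^2=\Big\{\int\mathbf 1_{\{q\le\Gamma_k<q+M\}}\,d\Gamma_{k^-}\ge1\Big\}.
\]
By \eqref{image}, $\bQ(\cB^1_q)\le k^{-6}$. Because $\Psi_q^{-1}$ is nonanticipating, membership in $\cB_q$ is determined by the part of the trajectory where $\Gamma_k<q+M$. Set
\[
\cB'_q=\cB_q\cap\Big\{\int_0^{(q-M)_+}\mathbf 1_{\cB_{q'}}\,dq'\le2k^{-2}\omega(k)\Big\}.
\]
For every trajectory, \eqref{M} gives
\begin{equation}\label{overlap}
\int_0^\infty\mathbf 1_{\cB'_q}\,dq\le2k^{-2}\omega(k)+M\le3k^{-2}\omega(k).
\end{equation}

Let $G_q\in\cF_{S'}$ be the event that the following four conditions hold:
\begin{enumerate}
\item[(i)] $q+k^{10}<\Gamma_k(S')$;
\item[(ii)] $\Gamma_{k^+}$ increases by at most $M/3$ in the window;
\item[(iii)] in the window, $|\tilde N|\le1$, $L^{-1}\le k^3$ and $L^{-1/2}\exp(\frac18\int_S^s|\gamma|^2)\le k^3$;
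\item[(iv)] $\int_0^{(q-M)_+}\mathbf 1_{\cB_{q'}}\,dq'\le2k^{-2}\omega(k)$.
\end{enumerate}

\begin{lemma}\label{good}
One has $\Psi_qG_q\subset\cB'_q$, and
\begin{equation}\label{bad}
\frac1{\omega(k)}\,\E\int_0^{\Gamma_k(S')}\mathbf 1_{G_q^c}\,dq\lesssim k^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
Take a trajectory in $G_q$. It agrees with its image as long as $\Gamma_k\le q$, so the image also satisfies (iv). We must show that the image belongs to $\cB_q$.

For $\tau_q\le s<\theta$ we have $k^{-3}\le L_s<k^6$. Since $\tilde x=x-\Lambda-\tilde N+\log L$, condition (iii) gives
\begin{equation}\label{track}
|\tilde x-x+\Lambda|\le\ell-1\ \text{ on }[\tau_q,\theta),\qquad\int_{\tau_q}^\theta|\tilde w-w|^2ds\lesssim\log k .
\end{equation}
If $g(\tilde x-k)>0$ at such a time, then $x\le k^+$, and so $g(x-k^+)=1$. By (ii) and \eqref{track},
\[
\tilde\Gamma_k(\theta)-q\le2M/3+C\log k<M .
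\]
If $L_\theta\ge k^6$, the image therefore belongs to $\cB^1_q$.

Otherwise $\theta$ is the end of the window. Consider the times at which $\Lambda=d_k$ and $g(x-k)>0$. By (i), $\Gamma_k$ increases by at least $k^{10}/5$ on this set, for either sign $\varepsilon$. By \eqref{track}, $\tilde x\le k^-$ there. So $\tilde\Gamma_{k^-}$ increases by at least $k^{10}/10-C\log k\ge1$ in the window, and the image belongs to $\cB^2_q$.

We turn to \eqref{bad}. By \eqref{threshold}, only values $q\le k\,\omega(k)$ occur. Condition (i) excludes a set of $q$ of length at most $k^{10}$.

The increment in (ii), integrated over the $q$ satisfying (i), is at most
\[
k^{10}\,\Gamma_{k^+}(S')\le k^{11}\omega(k^+).
\]
So (ii) excludes a further set of length at most $3k^{-3}\omega(k)$.

For each $q$, condition (iii) fails with probability $O(k^{-3})$. For $\tilde N$ this follows from \eqref{cost} and \eqref{mom1}, as in the proof of Lemma \ref{stop}. For the other two bounds it is the maximal inequality for supermartingales.

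Finally, let $q<\Gamma_k(S')$. By \eqref{threshold} and \eqref{M},
\[
\int_0^{(q-M)_+}\mathbf 1_{\cB^2_{q'}}\,dq'\le M\,\Gamma_{k^-}(S')\le k^{-2}\omega(k).
\]
Further, $\int_0^{k\omega(k)}\mathbf 1_{\cB^1_{q'}}\,dq'$ has mean at most $k^{-5}\omega(k)$. So outside an event of probability $k^{-3}$, condition (iv) holds for all $q<\Gamma_k(S')$. These four estimates prove \eqref{bad}.
\end{proof}

\subsection{End of the proof of Lemma \ref{gain}}
Let $G$ be the event that the stage has a bump $(k,q,\varepsilon)$ and that the corresponding event $G_q$ occurs. If $S'<s^*$, then $\Gamma(S')=\kappa$. So \eqref{law} and \eqref{bad} give
\begin{equation}\label{Gc}
\bQ\big(G^c\cap\{S'<s^*\}\big)\lesssim e^{-\kappa}+\sum_{k\ge\kappa}k^{-2}\lesssim1/\kappa .
\end{equation}

For fixed $(k,q,\varepsilon)$, consider the admissible shift equal to $h$ up to time $S$ and to $h_S+\tilde h$ afterwards. Let $R^{k,q,\varepsilon}$ be its ratio. When this bump is selected, $R_{S'}=R^{k,q,\varepsilon}_{S'}$. By \eqref{bayes} and Lemma \ref{good},
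\[
\E\big[R_{S'}^{k,q,\varepsilon}\mathbf 1_{G_q}\big]\le\frac{\E_{\bP'}[Z\,\mathbf 1_{G_q}]}{D_SJ_S}\le\frac{\E_{\bP'}\big[Z\,\mathbf 1_{\cB'_q}(Y'-h_S)\big]}{D_SJ_S}.
\]
The last expectation involves only $Y'$ and the labels, and their law under $\bP'$ does not depend on the bump. We can therefore integrate in $q$ under the expectation. By \eqref{law} and \eqref{overlap},
\[
\E[R_{S'}\mathbf 1_G]\le3R_S\sum_{k\ge\kappa}k^{-2}\lesssim R_S/\kappa .
\]
Since also $\E R_{S'}\le R_S$, the Cauchy--Schwarz inequality and \eqref{Gc} yield
\[
\E\big[R_{S'}^{1/2}\mathbf 1_{\{S'<s^*\}}\big]\lesssim(R_S/\kappa)^{1/2}.
\]
This proves Lemma \ref{gain} for large $\kappa_0$, and with it Proposition \ref{key} and Theorem \ref{main}.\qed

\section{The case of compact groups}\label{compact}

Let $G$ be a compact connected Lie group with a bi-invariant metric and Lie algebra $\mathfrak g$, and let $U\in C^\infty(G)$. We realize the diffusion on $G$ as a limit of images of diffusions on flat tori. The dimension of these tori tends to infinity, which Theorem \ref{main} allows.

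Call $X\in\mathfrak g$ periodic if $\exp X$ is the identity. Every element of $\mathfrak g$ is tangent to a maximal torus, so the directions of periodic elements are dense. The convex cone generated by their tensor squares therefore contains all positive definite tensors. In particular,
\[
\mathrm{Id}_{\mathfrak g}=\sum_{i=1}^dc_i\,X_i\otimes X_i
\]
for some $c_i>0$ and periodic $X_i$. Extend $c_i$ and $X_i$ to sequences of period $d$.

We give the torus $\mathbb X_N=(\R/\Z)^{dN}$ the flat metric $|h|^2=N\sum h_i^2/c_i$. Its Laplacian is $N^{-1}\sum c_i\partial_i^2$. For $\theta\in\mathbb X_N$ define
\[
g_i=\exp(\theta_1X_1)\cdots\exp(\theta_iX_i),\qquad\Phi=g_{dN},\qquad Z_i=\mathrm{Ad}(g_{i-1})X_i .
\]
Let $\cL_N$, $P_t^N$ and $\mu_N$ be the generator, the semigroup and the probability measure on $\mathbb X_N$ given by the potential $U\circ\Phi$.

\begin{lemma}\label{transfer}
If \eqref{weak} holds for all the semigroups $P^N_t$ with the same $T$ and $\mathsf C$, then it holds on $G$ with these $T$ and $\mathsf C$.
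\end{lemma}

\begin{proof}
Let $\theta$ be uniformly distributed, and let $\pi$ be a nontrivial irreducible unitary representation of $G$. The mean of $\pi(\exp(\theta_iX_i))$ is the orthogonal projection onto $\ker d\pi(X_i)$. Since the $X_i$ span $\mathfrak g$, any $d$ consecutive projections have no common nonzero fixed vector. Their product thus has norm less than $1$. So the mean of $\pi(g_i^{-1}g_{i'})$ decays exponentially in $i'-i$.

By the Peter--Weyl theorem, the law of $\Phi$ tends weakly to Haar measure, and hence $\Phi_*\mu_N\to\mu$ weakly. Expanding the square, one also sees that the averages of $\pi(g_i)$ over a residue class modulo $d$ tend to $0$ in $L^2$. We apply this to the irreducible components of $\mathrm{Ad}\otimes\mathrm{Ad}$ and get, in $L^2$,
\[
\Sigma_N:=\frac1N\sum_{i=1}^{dN}c_i\,Z_i\otimes Z_i\ \longrightarrow\ \int_G(\mathrm{Ad}\,g)^{\otimes2}\,\mathrm{Id}_{\mathfrak g}\,dg=\mathrm{Id}_{\mathfrak g}.
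\]

Adding $\delta$ to $\theta_i$ multiplies $\Phi$ on the left by $\exp(\delta Z_i)$. Regarding the $Z_i$ as right-invariant vector fields, we have for smooth $F$
\[
\cL_N(F\circ\Phi)=\frac1{2N}\sum_ic_i\big(Z_i^2F-Z_iU\,Z_iF\big)(\Phi).
\]
This differs from $(\cL F)\circ\Phi$ by at most $C(G,U)\,|\Sigma_N-\mathrm{Id}_{\mathfrak g}|\,\|F\|_{C^2}$. The densities of the $\mu_N$ are bounded uniformly in $N$. Duhamel's formula therefore gives, for smooth $f$ and each $t$,
\[
\big\|P_t^N(f\circ\Phi)-(P_tf)\circ\Phi\big\|_{L^2(\mu_N)}\to0 .
\]
For a finite set of times, the set $\{\max_t|P_tf|>\alpha\}$ is open. So \eqref{weak} passes to the limit for smooth $f$ and finitely many times, and this suffices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{groups}]
For a constant potential on a flat torus, \eqref{hyp} holds with every $K>0$. Theorem \ref{main} then gives \eqref{weak} on $\mathbb X_N$ with $T=\infty$ and an absolute constant, and Lemma \ref{transfer} applies. The heat semigroup of a normal homogeneous space $G/H$ is that of $G$, acting on right $H$-invariant functions.
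\end{proof}

\begin{proof}[Proof of Theorem \ref{lattice}]
Here constants may depend on $G_0$ and $a$. Choose the $c_i$ and $X_i$ for $G_0$, and use a copy of them at each site $z\in\mathcal S$. Then $\mathbb X_N$ is a product of tori, one for each site, and $\Phi=(\Phi_z)$ acts site by site. By Theorem \ref{main} and Lemma \ref{transfer}, it is enough to verify \eqref{hyp} for $U\circ\Phi$ with $K$ independent of $N$ and $\mathcal S$.

Let $h=(h_z)$ be a tangent vector to $\mathbb X_N$. By the Cauchy--Schwarz inequality and the choice of the metric, $\sum_i|h_{z,i}|\lesssim|h_z|$. Realize $G_0$ as a group of unitary matrices. The product rule shows that the first and second derivatives of each partial product $g_{z,i}$ in the direction $h$ are $O(|h_z|)$ and $O(|h_z|^2)$, respectively.

It follows that the second derivative of $U_\gamma\circ\Phi$ in the direction $h$ is $O(\sum|h_z|^2)$, where the sum is over the sites occurring in $U_\gamma$. Summing over $\gamma$, we obtain the first condition in \eqref{hyp}.

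The function $W$ associated with $U\circ\Phi$ is
\[
W=\sum_z\frac1N\sum_ic_i\Big(\frac18(Z_{z,i}U)^2-\frac14Z_{z,i}^2U\Big)(\Phi).
\]
The expression in parentheses is a function of $g_{z,i-1}$ and of the $\Phi_{z'}$ for the at most $a^2$ sites $z'$ that share a term with $z$. Its $C^2$ norm is bounded. So its second derivative in the direction $h$ is $O(|h_z|^2+\sum_{z'}|h_{z'}|^2)$. Averaging over $i$ and summing over $z$, we obtain the second condition in \eqref{hyp}.
\end{proof}

\section{A remark on large $t$}\label{large}

For Ornstein--Uhlenbeck semigroups in a fixed dimension, it is shown in \cite{CCS2} that the part $t>1$ of the maximal operator satisfies \eqref{weak} with an extra factor $(\log\alpha)^{-1/2}$, for $\|f\|_1=1$ and large $\alpha$. For a single time and the standard semigroup, this factor is available with a dimension-free constant \cite{EL,Le}. For the maximal operator, no factor tending to zero is.

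\begin{proposition}
Let $U(x)=|x|^2+\mathrm{const}$ on $\R^n$. For every $\alpha>1$,
\[
\sup_n\ \sup_{\|f\|_1=1}\ \mu\Big\{\sup_{1<t<2}|P_tf|>\alpha\Big\}\ge\frac1\alpha .
\]
\end{proposition}

\begin{proof}
Let $H_k$ be the normalized Hermite polynomial of degree $k$, so that $P_tH_k=e^{-kt}H_k$. Fix $\delta>0$ and integers $J,D\ge2$, and let $k_j=2D^{2j}$. In dimension $n=NJ$ put
\[
f(x)=\prod_{j=1}^J\prod_{i=1}^N\big(1+\delta N^{-1/2}e^{k_j}H_{k_j}(x_{ij})\big).
\]
Since the degrees are even, $f$ is a probability density for large $N$. By the central limit theorem and the law of large numbers, the finite-dimensional distributions of $t\mapsto P_tf$ tend, as $N\to\infty$, to those of
\[
\prod_{j=1}^J\exp\big(\delta_j(t)\,\eta_j-\delta_j(t)^2/2\big),\qquad\delta_j(t)=\delta e^{-k_j(t-1)},
\]
where the $\eta_j$ are independent standard Gaussian variables.

At $t=1+D^{-2l-1}$, this product tends to $\prod_{j\le l}e^{\delta\eta_j-\delta^2/2}$ as $D\to\infty$. These are the values of the martingale $e^{B_s-s/2}$ at the times $s=l\delta^2$, $1\le l\le J$. That martingale exceeds $\alpha$ at some time with probability $1/\alpha$. Let $J\to\infty$ and then $\delta\to0$.
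\end{proof}

\end{document}
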